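\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{problem}[1]{\begin{quote}\textbf{#1:}\ }{\end{quote}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\combs}{\textsc{Combs}}
\newcommand{\threesum}{\textsc{3sum}}

\begin{document}

\title{Finding a Line Through Many Combs\\ Is Hard Even Without 3SUM}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a problem that underlies many lower bounds in computational
geometry.  A \emph{comb} is a finite set of points on a vertical line.  Given
$k$ equally spaced combs of size $O(n)$, the problem is to decide whether some
line passes through a point of each.  The case $k=3$ is \threesum, whose
conjectured quadratic complexity was recently disproved.

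We prove that the Strong Exponential Time Hypothesis rules out running time
$O(n^{2-\eps})$ once $k$ is a large enough constant, depending on $\eps$.
Under the same hypothesis, the known near-quadratic algorithms for longest
arithmetic progressions, largest collinear subsets, covering by strips, and
minimum-link paths have the optimal exponent.  The argument extends to every
fixed dimension, where it determines the exponents of maximum halfspace depth,
ball placement, Tukey depth, and least median of squares regression.
\end{abstract}


\section{Introduction}

For thirty years, the usual explanation for a stubborn quadratic running time
in geometry has been a reduction from \threesum, the problem of finding three
numbers in a set that add up to zero.  Gajentaan and Overmars~\cite{GO95} gave
such reductions for collinearity, covering, separation, and visibility
problems.  Later authors added minimum-link paths~\cite{MPS14}, depth in
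arrangements of disks~\cite{AH08}, and robust regression~\cite{EHM06}.  In
October 2026, Alman and Vassilevska Williams~\cite{AV26} showed that \threesum\
has a truly subquadratic algorithm.  The reductions are still correct, but they
no longer exclude anything.

Fischer~\cite{Fis26} posed the task of deciding which of these problems remain
hard under a credible hypothesis.  He also observed that many of the old
reductions can start from the following problem, for any constant $k\ge 4$.

\begin{problem}{$k$-AP}
Does a given subset of $\{1,\dots,n\}$ contain an arithmetic progression of $k$
distinct numbers?
\end{problem}

The hypothesis that $k$-AP needs essentially quadratic time was introduced in
2026 by Dudek \emph{et al.}~\cite{DFG26}.  As far as we know, it has not been
derived from any hypothesis about satisfiability.  Less is known in higher
dimensions.  Several basic problems have algorithms with running time about
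$n^d$.  Reductions from $(d+1)$-\textsc{sum}~\cite{Eri99b,EHM06} can support
only the exponent $\lceil (d+1)/2\rceil$, and for even $d$ that hypothesis has
also been refuted~\cite{CIMY26}.  The remaining evidence consists of reductions
from affine degeneracy testing~\cite{EHM06}, whose own complexity is open, and
conditional bounds of the form $n^{\Omega(d)}$~\cite{GKR09}.

In this paper we obtain the exact exponents from the standard assumption about
satisfiability, the Strong Exponential Time Hypothesis of Impagliazzo and
Paturi~\cite{IP01}.

\begin{problem}{SETH}
For every $\delta>0$ there is an integer $q$ such that satisfiability of
$q$-CNF formulas with $N$ variables cannot be decided in $O(2^{(1-\delta)N})$
time.
\end{problem}

Our reduction resembles a construction of Soss, Erickson, and
Overmars~\cite{SEO03} for polygonal chains.  They store two sets of numbers as
the teeth of two combs, and a third set as a family of mirrors.  Reflection in
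the mirror $b$ carries the tooth $c$ onto the tooth $a$ exactly when $a+c=2b$.
They then use a \emph{canonical} chain, whose layout depends only on the input
size, and load the input into it afterward.  We borrow their terms.  Our layout
is also canonical, and collinearity can be viewed as repeated reflection.  In a row of combs, each comb supplies the mirrors for its two
neighbors.  A choice of teeth that passes all these tests lies on a line.
Arranging the combs in a grid gives the following problem, which for $d=2$ is
the bounded-coordinate case of Fischer's $k$-GeomBase~\cite{Fis26}.

\begin{problem}{$\combs(d,k)$}
Let $G=\{0,\dots,k-1\}^{d-1}$.  Given a set $A_s\subseteq\{-n,\dots,n\}$ for
each $s\in G$, is there an affine function $h\colon\R^{d-1}\to\R$ such that
$h(s)\in A_s$ for every $s\in G$?
\end{problem}

We call the sets $A_s$ \emph{combs}, their elements \emph{teeth}, and such a
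function $h$ a \emph{solution}.  The new ingredient is that a canonical grid of
combs already contains, for any few variables of a formula, a comb that can
read them all.  To load the formula, we only have to break off some teeth.

In Section~\ref{sec-combs}, we show that SETH excludes running time
$O(n^{d-\eps})$ for $\combs(d,k)$ when $k$ is a large enough constant.  In
Section~\ref{sec-ap}, we deduce the corresponding bounds for $k$-AP and for
finding $k$ collinear points.  Section~\ref{sec-walls} treats covering and path
problems in the plane, and Section~\ref{sec-depth} treats depth and regression
in any fixed dimension.

Our constant $k$ grows as $\eps$ shrinks.  Thus we do not prove the $k$-AP
hypothesis for any single $k$, and we prove nothing about three collinear
points.  The growth of $k$ is harmless for problems, such as finding a longest
progression, whose statement does not mention $k$.  All our reductions are
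deterministic.  They run on a word RAM and, after scaling, produce integer
coordinates with $O(\log n)$ bits.  Hidden constants may depend on $d$, $k$,
and~$\eps$.


\section{Combs and formulas}
\label{sec-combs}

Let $v_1,\dots,v_d$ be the origin and the $d-1$ standard unit vectors of
$\R^{d-1}$.  We call these points the \emph{corners}.  An affine function is
determined by its values at the corners:
\begin{equation}
\label{eq-interp}
  h(s)=h(v_1)+\sum_{i=2}^{d}s_{i-1}\bigl(h(v_i)-h(v_1)\bigr).
\end{equation}
So we can solve $\combs(d,k)$ in $O(n^d)$ time by trying every choice of teeth
at the corners.  This section gives evidence that little more can be done.

\begin{conjecture}
\label{conj-combs}
For every $d\ge2$ and $\eps>0$, and for all sufficiently large $k$, the problem
$\combs(d,k)$ cannot be solved in $O(n^{d-\eps})$ time.
\end{conjecture}

A small example shows how one comb can listen to two others.  If $h$ is an
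affine function of one variable with integer coefficients, then
$h(4)\equiv h(0)\pmod 2$ and $h(4)\equiv h(1)\pmod 3$.  By removing teeth from
comb~$4$, we can therefore forbid any combination of a residue of $h(0)$ modulo
$2$ and a residue of $h(1)$ modulo~$3$.  We will store the variables of a
formula in such residues.  To keep the number of combs constant, we use a fixed
set of primes and reuse it in every digit of a long number.

Encoding truth values as residues, and clauses as forbidden residue classes,
goes back to Stockmeyer and Meyer~\cite{SM73}.  Splitting the variables into
equal groups is due to Williams~\cite{Wil05}.  Chinese remaindering also
appears in the SETH lower bounds for furthest pairs and related problems in
slowly growing dimension~\cite{Wil18,Chen20,SXY26}.

\begin{theorem}
\label{thm-combs}
SETH implies Conjecture~\ref{conj-combs}.
\end{theorem}

\begin{proof}
The problem only gets harder as $k$ grows.  To pass from $k\ge2$ to a larger
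$k'$, put the full comb $\{-2dk'n,\dots,2dk'n\}$ at every new position.
By~\eqref{eq-interp}, every solution meets these combs.  So if the conjecture
fails, there are $d\ge2$ and $0<\eps<1$ such that $\combs(d,k)$ can be solved
in $O(n^{d-\eps})$ time for \emph{every} $k$.  Let $\delta=\eps/(2d)$.  We show
that $q$-CNF satisfiability can then be decided in $O(2^{(1-\delta)N})$ time
for every~$q$.

We first fix some constants.  Let $r=\lceil 2q/\delta\rceil$, and for an
integer $w$ define
\[
  k=2^{(w+1)q},\qquad B=2^{(w+1)r},\qquad L=2dkB .
\]
As $w$ grows, the ratio $(\log_2L)/(rw)$ tends to $1+q/r\le1+\delta/2$.  By the
prime number theorem, we can therefore choose $w$ so that
\begin{equation}
\label{eq-base}
  L\le 2^{(1+\delta)rw}
\end{equation}
and so that there are at least $dr$ primes between $2^w$ and $2^{w+1}$.  Fix
distinct primes $p_{ij}$ in this range, for $1\le i\le d$ and $1\le j\le r$.

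Next we describe the canonical layout for formulas with $N$ variables.  After
adding a constant number of unused variables, we may assume that $N=drwD$ for
an integer $D$.  Divide the variables into \emph{blocks} of size $w$, indexed
by triples $(i,j,t)$ with $1\le i\le d$, $1\le j\le r$, and $0\le t<D$.  To
\emph{read block $(i,j,t)$ from an integer $y$}, take the least nonnegative
residue of $y$ modulo $p_{ij}$, and assign its last $w$ binary digits to the
variables of the block.  Because $p_{ij}>2^w$, every assignment to the block is
read from some residue.  We say that a position $s\in G$ \emph{sees} block
$(i,j,t)$ if
\[
  s\equiv v_i \pmod{p_{ij}}
\]
in every coordinate.

Any $q$ variables are seen from a common position.  Indeed, their blocks
involve at most $q$ distinct primes, and each prime $p_{ij}$ prescribes a
single residue vector $v_i$.  The product of these primes is less than $k$, so
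the Chinese remainder theorem, applied to each coordinate, gives a suitable
$s\in G$.

Call an integer $z$ \emph{regular} if it can be written as
$z=\sum_{t=0}^{D-1}z_tL^t$ with integer \emph{digits} $|z_t|<L/2$.  The digits
of a regular integer are unique, and its absolute value is less than $n=L^D$.
In the canonical layout, the comb at a corner contains the regular integers
whose digits all lie in $[0,B)$.  Every other comb contains all regular
integers.  A tooth $z$ at position $s$ defines a partial assignment: each block
$(i,j,t)$ seen from $s$ is read from the digit~$z_t$.

Now we load a $q$-CNF formula $\Phi$.  We break off a tooth if its partial
assignment sets every literal of some clause of $\Phi$ to false.  Let $A_s$ be
the set of teeth that remain at position~$s$.

To see that this works, consider any affine function $h$ whose values at the
corners are canonical teeth, say $h(v_i)=\sum_t x_{it}L^t$ with
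$0\le x_{it}<B$.  Let $\sigma_h$ be the complete assignment in which each block
$(i,j,t)$ is read from $x_{it}$.  Every assignment arises in this way.  This
follows from the Chinese remainder theorem, because
$p_{i1}\cdots p_{ir}<B$.

Let $h_t$ be the affine function with $h_t(v_i)=x_{it}$ for all $i$.  Then
$h=\sum_t h_tL^t$, since the two sides agree at the corners.
By~\eqref{eq-interp}, each $h_t$ has integer coefficients, and
$|h_t(s)|<dkB=L/2$ for all $s\in G$.  Thus $h(s)$ is a canonical tooth at $s$,
and its digits are the numbers $h_t(s)$.  Moreover, if $s$ sees block
$(i,j,t)$, then
\[
  h_t(s)\equiv h_t(v_i)=x_{it}\pmod{p_{ij}} .
\]
So the partial assignment of the tooth $h(s)$ is exactly the restriction of
$\sigma_h$ to the blocks seen from $s$.

If $\sigma_h$ satisfies $\Phi$, none of the teeth $h(s)$ is broken, and $h$ is
a solution.  If $\sigma_h$ violates a clause, then some position $s$ sees all
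the variables of that clause, and the tooth $h(s)$ is broken.  Every solution
takes canonical values at the corners, so the combs have a solution if and only
if $\Phi$ is satisfiable.

Finally, \eqref{eq-base} gives $n\le2^{(1+\delta)N/d}$.  We build the combs in
$nN^{O(1)}$ time, which is $O(n^{d-\eps})$ because $d-\eps>1$.  Since
$(1+\delta)(1-\eps/d)\le1-\delta$, the total time is $O(2^{(1-\delta)N})$.  The
constant $\delta$ does not depend on $q$, so SETH fails.
\end{proof}

From now on we assume that $k\ge3$ and that no comb is empty.  Some of our
reductions need a little room around each tooth, which the next lemma provides.
Let $\eta=1/(2dk)$.

\begin{lemma}
\label{lem-round}
If an affine function $h$ is within distance $\eta$ of a tooth of $A_s$ at
every $s\in G$, then the combs have a solution.
\end{lemma}

\begin{proof}
Let $h'$ be the affine function whose value at each corner is the tooth nearest
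to $h$.  By~\eqref{eq-interp}, each $h'(s)$ is an integer, and
$|h(s)-h'(s)|\le\eta+2(d-1)(k-1)\eta$.  The distance from $h'(s)$ to $A_s$ is
therefore at most $2\eta(1+(d-1)(k-1))<1$.  Hence $h'(s)\in A_s$.
\end{proof}


\section{Progressions and collinear points}
\label{sec-ap}

We now turn to two problems in which the input is a single set.
Erickson~\cite{Eri99a} showed how to find a longest arithmetic progression
among $n$ numbers in $O(n^2)$ time.  A largest collinear subset of $n$ points
in the plane can be found within the same bound, by building the dual
arrangement~\cite{EOS86}.  Both problems are \threesum-hard~\cite{DGS20,GO95}.

We cannot simply take the union of the combs, because a single comb is
collinear and may contain long progressions.  The remedy is Behrend's
observation~\cite{Beh46} that a line meets a sphere at most twice.  Solymosi
and Stojakovi\'c~\cite{SS13} used spheres in a similar way to build planar sets
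with many $k$-point lines, and Abboud, Lewi, and Williams~\cite{ALW14} used
them in reductions.

\begin{theorem}
\label{thm-ap}
Assume SETH.  For every $\eps>0$ and all sufficiently large $k$, no algorithm
with running time $O(n^{2-\eps})$ can solve $k$-AP, or decide whether $n$
points in the plane include $k$ collinear points.  In particular, neither a
longest arithmetic progression nor a largest collinear subset can be found in
$O(n^{2-\eps})$ time.
\end{theorem}

\begin{proof}
We may assume that $\eps<1$.  We reduce $\combs(2,k)$ to $O(n^{\eps/2})$
instances of either problem, each of size $O(n)$ and each built in $O(n)$ time.
An $O(n^{2-\eps})$ algorithm would then solve $\combs(2,k)$ in
$O(n^{2-\eps/2})$ time, contradicting Theorem~\ref{thm-combs}.

Let $D=\lceil12/\eps\rceil$ and $b=\lceil(2n+1)^{1/D}\rceil$.  For $u\in\Z^D$,
write $\operatorname{val}(u)=\sum_{t=0}^{D-1}u_tb^t$.  For each triple
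$\rho=(\rho_0,\rho_1,\rho_2)$ of integers in $[-Db^2,Db^2]$, let $Q_\rho$ be
the set of integer points $(s,u)$ such that
\[
  0\le s<k,\qquad u\in[-kb,kb]^D,\qquad \operatorname{val}(u)\in A_s,\qquad
  \|u\|^2=\rho_0+2s\rho_1+s^2\rho_2 .
\]
There are $O(b^6)=O(n^{\eps/2})$ triples.  Each set $Q_\rho$ has $O(n)$ points
and can be listed in $O(n)$ time.

Suppose $h(s)=x+sy$ is a solution.  Then $x$ and $y$ are integers of absolute
value at most $2n$.  So $x=\operatorname{val}(X)$ and $y=\operatorname{val}(Y)$
for integer vectors $X$ and $Y$ with entries in $(-b,b)$.  For
$\rho=(\|X\|^2,X\cdot Y,\|Y\|^2)$, the set $Q_\rho$ contains the $k$ equally
spaced collinear points $(s,X+sY)$.

Conversely, suppose some line contains $k$ points of some $Q_\rho$.  The points
with a given value of $s$ lie on a sphere and $k\ge3$, so $s$ is not constant
on the line.  The line therefore contains one point $(s,u(s))$ for each
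$s=0,\dots,k-1$, and $u(s)$ is an affine function of $s$.  Then
$\operatorname{val}(u(s))$ is a solution.

It remains to map $Q_\rho$ into the integers and into the plane.  For $k$-AP,
let $\beta=4kb+1$ and send $(s,u)$ to
\[
  1+s\beta^D+\sum_{t=0}^{D-1}(u_t+kb)\beta^t .
\]
This map is injective, and its values are positive integers of size $O(n)$.
Adding two digits $u_t+kb$ never causes a carry.  So three points satisfy
$P+P''=2P'$ if and only if their images do.  The image therefore contains a
$k$-term progression if and only if $Q_\rho$ contains $k$ equally spaced
collinear points.

For collinearity, number the coordinates of $P\in\Z^{D+1}$ from $0$ to $D$, let
$T=8k^2b^2+1$, and define the linear map
\[
  \pi(P)=\Bigl(\sum_{i=0}^{D}P_iT^{i},\ \sum_{j=0}^{D}P_jT^{(D+1)j}\Bigr).
\]
If $U$ and $V$ are differences of points of $Q_\rho$, their entries have
absolute value at most $2kb$, and
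\[
  \det\bigl(\pi(U),\pi(V)\bigr)=\sum_{i,j}(U_iV_j-U_jV_i)\,T^{i+(D+1)j}.
\]
The exponents in this sum are distinct, and the coefficients have absolute
value less than $T$.  So the sum vanishes only if every coefficient does, that
is, only if $U$ and $V$ are linearly dependent.  Similarly, $\pi(U)=0$ only if
$U=0$.  Thus $\pi$ is injective on $Q_\rho$, and three points of $Q_\rho$ are
collinear if and only if their images are.  The images have $O(\log n)$-bit
coordinates.
\end{proof}


\section{Strips and walls}
\label{sec-walls}

Gajentaan and Overmars~\cite{GO95} turned three rows of points into three walls
with small holes, or dually into three families of parallel strips.
Fischer~\cite{Fis26} observed that such reductions work equally well for $k$
rows, and listed nineteen problems to which this applies.  By
Theorem~\ref{thm-combs}, any problem that admits a near-linear-time reduction
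from $\combs(2,k)$ for every fixed $k$ has no $O(n^{2-\eps})$ algorithm, unless
SETH fails.  So the reductions behind his list now prove hardness under SETH.
The list includes deciding whether triangles cover a triangle, finding a hole
in a union of triangles, computing the area of such a union, separating
segments by a line, and testing visibility between two segments.

We give the details for two problems.  The first is the basic covering problem
on that list, which can be solved in $O(n^2)$ time.  The second is not on the
list.  Mitchell, Rote, and Woeginger~\cite{MRW92} compute a minimum-link path
among obstacles in $n^2\log^{O(1)}n$ time.  Whether subquadratic time is
possible is Problem~22 of the Open Problems Project~\cite{TOPP}.  Our
construction adapts the \threesum-hardness proof of Mitchell, Polishchuk, and
Sysikaski~\cite{MPS14}.

\begin{theorem}
\label{thm-walls}
Assume SETH.  For every $\eps>0$, neither of the following can be decided in
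$O(n^{2-\eps})$ time:
\begin{enumerate}
\item[(a)] whether $n$ closed strips cover a given rectangle;
\item[(b)] whether two points in a polygon with holes, with $n$ vertices in
  total, can be joined inside the polygon by a path with at most three links.
\end{enumerate}
\end{theorem}

\begin{proof}
We give linear-time reductions from $\combs(2,k)$ for every fixed $k$.  Let
$R=5kn$.  The points of $[-R,R]$ at distance at least $\eta$ from $A_s$ form
$O(n)$ disjoint closed intervals, which we call the \emph{gaps} of comb~$s$.

For (a), take the rectangle $[-n,n]\times[-2n,2n]$.  For each gap $I$ of each
comb $s$, take the strip $\{(x,y)\mid x+sy\in I\}$.  A solution $h(s)=x+sy$
gives an uncovered point $(x,y)$ of the rectangle.  Conversely, if a point
$(x,y)$ of the rectangle is uncovered, then each $x+sy$ lies in $[-R,R]$ and in
no gap of comb $s$.  Lemma~\ref{lem-round} then gives a solution.

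For (b), let $\theta=\eta/(4n)$ and start with the room $[-1,k]\times[-R,R]$.
For each gap $I$ of each comb $s$, remove the thin wall
$[s-\theta,s+\theta]\times I$.  Walls that touch the floor or ceiling merge
with the outer boundary.  The two points to be joined are $(-2\theta,4n)$ and
$(k-1+2\theta,4n)$.

A solution $h$ has slope at most $2n$ in absolute value.  Over the interval
$[s-\theta,s+\theta]$ it stays within $\eta/2$ of a tooth, so its graph misses
every wall.  We obtain a path with three links by moving down to this graph,
along it, and up again.

Now consider any path with at most three links.  Suppose its first link reaches
the line $x=0$.  It does so at height at least $-n-\eta$, so at $x=-\theta$ its
height is at least $(3n-\eta)/2>n+\eta$.  It therefore runs into the topmost
wall of comb $0$, which is impossible.  Symmetrically, the last link does not
reach the line $x=k-1$.  So there is a middle link that crosses all the lines
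$x=0,\dots,k-1$, each within distance $\eta$ of a tooth.
Lemma~\ref{lem-round} again gives a solution.
\end{proof}


\section{Depth and regression in higher dimensions}
\label{sec-depth}

Finally, we consider four problems in an arbitrary fixed dimension.

\begin{problem}{Maximum Depth}
Given $n$ closed halfspaces in $\R^d$, what is the largest number of them with
a common point?
\end{problem}

\begin{problem}{Ball Placement}
Given $n$ points in $\R^d$ and a radius, how many of the points can one closed
ball of that radius cover?
\end{problem}

\begin{problem}{Tukey Depth}
Given $n$ points in $\R^{d+1}$, what is the smallest number of them in a closed
halfspace whose boundary contains the origin?
\end{problem}

\begin{problem}{Least Median of Squares}
Given $n$ points $(s,y)\in\R^{d-1}\times\R$, which affine function $h$
minimizes the median of the residuals $|y-h(s)|$?
\end{problem}

Each of these can be solved in $O(n^d\log n)$ expected time.  For the first
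two, it is enough to examine the arrangement of hyperplanes or
spheres~\cite{EOS86,CL86}.  The bound for Tukey depth is due to Rousseeuw and
Struyf~\cite{RS98}, and the bound for regression to Erickson, Har-Peled, and
Mount~\cite{EHM06}.  We show that the exponent is optimal in all four cases.

The reductions share a familiar counting device, used for example
in~\cite{EHM06}.  Each tooth is replaced by a pair of objects, and both members
of a pair count only if the tooth is hit.

\begin{theorem}
\label{thm-depth}
Assume SETH.  For every $d\ge2$ and $\eps>0$, none of these four problems can
be solved in $O(n^{d-\eps})$ time.
\end{theorem}

\begin{proof}
We give near-linear-time reductions from $\combs(d,k)$ for every fixed $k$.
Let $g=k^{d-1}$ be the number of combs, and let $m=O(n)$ be the total number of
teeth.  Write $a_s=(1,s)\in\R^d$.  We identify an affine function with its
coefficient vector $x\in\R^d$, so that $h(s)=a_s\cdot x$.  Note that
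$\|a_s\|\le dk$, and that $\|x\|\le2dn$ for every solution.

For maximum depth, replace each tooth $z\in A_s$ by the two halfspaces
\[
  a_s\cdot x\le z+\eta \qquad\text{and}\qquad a_s\cdot x\ge z-\eta .
\]
Every point $x$ lies in at least one of the two.  It lies in both exactly when
$|a_s\cdot x-z|\le\eta$, which holds for at most one tooth of each comb.  By
Lemma~\ref{lem-round}, some point has depth at least $m+g$ if and only if the
combs have a solution.

For ball placement, we approximate these halfspaces by balls of a common radius
$R$.  For each halfspace $H$, let $H'$ and $H''$ be the smaller halfspaces
obtained by replacing $\eta$ with $\eta/2$ and with $0$.  Consecutive boundary
hyperplanes are at least $2\tau$ apart, where $\tau=\eta/(4dk)$.  Take the ball
of radius $R$ inside $H'$ that touches the boundary of $H'$ at its point $f$
nearest the origin, and let $c$ be its center.  If $x\in H''$ and
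$\|x\|\le2dn$, then
\[
  \|x-c\|^2\le\|x-f\|^2-4R\tau+R^2\le(R-\tau)^2 ,
\]
provided that $2R\tau\ge\|x-f\|^2$.  Since $\|f\|\le n+1$, an integer
$R=O(n^2)$ suffices.  Round $c$ to a rational point with $O(\log n)$ bits,
moving it by at most $\tau$.  The ball still lies in $H$, and it still contains
every such point $x$.  Thus no point lies in more balls than halfspaces, while
a solution lies in at least $m+g$ balls.  It follows that some ball of radius
$R$ covers at least $m+g$ of the centers if and only if the combs have a
solution.

For Tukey depth, replace each tooth $z\in A_s$ by the two points
$(a_s,-z-\eta)$ and $(-a_s,z-\eta)$ in $\R^{d+1}$.  The depth of the origin is
$2m$ minus the largest number of points that have negative inner product with a
common vector $(x,\lambda)$.  Both points of a pair have this property exactly
when
\[
  \lambda(z-\eta)<a_s\cdot x<\lambda(z+\eta).
\]
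These inequalities force $\lambda>0$ and $|a_s\cdot x/\lambda-z|<\eta$, so they
hold for at most one tooth of each comb.  If the count reaches $m+g$, they hold
for a tooth of every comb, and Lemma~\ref{lem-round} applies to $x/\lambda$.
Conversely, if $x$ is a solution, the vector $(x,1)$ counts at least one point
of every pair and both points of $g$ pairs.  So the depth is at most $m-g$ if
and only if the combs have a solution.

For least median of squares, replace each tooth $z\in A_s$ by the two points
$(s,z+2n)$ and $(s,z-2n)$.  Add the $2g-1$ extra points $(v_1,10nj)$, for
$1\le j\le2g-1$.  There are now $2m+2g-1$ points, so the median residual is at
most $2n$ if and only if at least $m+g$ residuals are at most $2n$.  Call such
residuals \emph{small}.

Both points of a pair have small residuals exactly when $h(s)=z$.  If an extra
point has a small residual, then no other point over $v_1$ does.  So at most
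$|A_s|+1$ points over $s$ have small residuals, and equality implies
$h(s)\in A_s$.  Conversely, if $h$ is a solution, then $|h(s)-z|\le2n$ for
every $z\in A_s$, so every pair has at least one small residual and equality
holds for all $s$.  Thus the optimal median residual is at most $2n$ if and
only if the combs have a solution.
\end{proof}

We close by noting that Theorems~\ref{thm-walls} and~\ref{thm-depth}, and the
last sentence of Theorem~\ref{thm-ap}, need less than SETH.  It is enough to
assume that, for every $\delta>0$, CNF formulas with polynomially many clauses
of \emph{arbitrary} width cannot be decided in $O(2^{(1-\delta)N})$ time.

To see this, let $q=\lceil\sqrt N\rceil$ and apply Schuler's
branching~\cite{Sch05}.  While some clause has more than $q$ literals, either
cut it down to its first $q$ literals or set those literals to false.  Each
branch has $N^{O(1)}$ steps, and at most $N/q$ of them are of the second kind.
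So the formula is satisfiable if and only if one of $2^{o(N)}$ formulas of
width $q$ is.  In the proof of Theorem~\ref{thm-combs} we can now take
$r=O(\sqrt N)$ and $w=O(\log N)$.  The padding adds $o(N)$ variables, and
$k=2^{o(N)}=n^{o(1)}$.  The size and running time of each of our reductions
depend polynomially on $k$, so the exponents are unchanged.


\end{document}
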